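\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\hX}{\hat X}
\newcommand{\hb}{\hat b}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
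\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\NS}{NS}

\title{T-duality of $BAA$ and $BBB$-branes\\ for compact hyperk\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kapustin and Witten predicted that T-duality of holomorphic integrable systems turns complex Lagrangians with flat bundles ($BAA$-branes) into bundles with hyperholomorphic connections ($BBB$-branes). For general Lagrangians this has been checked only in the semi-flat approximation, which ignores the singular fibers.

We prove it for the true Ricci-flat metrics on compact hyperk\"ahler manifolds whose Lagrangian fibrations are dual via a Poincar\'e sheaf. The Fourier--Mukai transform of every $BAA$-brane which is finite over the base carries a hyperholomorphic connection once the fibers are small enough, with a threshold depending only on the homology class of the brane. Conversely, every bundle which stays hyperholomorphic as the fibers shrink is the transform of a $BAA$-brane. This gives an equivalence between the category of finite $BAA$-branes and that of $BBB$-branes which are flat on the fibers. The Lagrangians may be singular, non-reduced and non-atomic.
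\end{abstract}

\section{Introduction}

According to Strominger, Yau and Zaslow \cite{SYZ}, mirror manifolds are dual torus fibrations, and their branes are related by a fiberwise Fourier transform. On a hyperk\"ahler manifold one can ask for branes which are compatible with all three K\"ahler structures. The basic $BAA$-branes are complex Lagrangians with flat unitary bundles. The basic $BBB$-branes are bundles with a connection that is holomorphic in every complex structure. Kapustin and Witten \cite{KW} conjectured that for dual integrable systems the transform exchanges the two kinds.

Over the smooth fibers there is an explicit semi-flat metric, for which the transform can be computed by hand. This goes back to Arinkin and Polishchuk \cite{AP}, Leung, Yau and Zaslow \cite{LYZ} and Bruzzo, Marelli and Pioli \cite{BMP}. Franco and Jardim \cite{FJ} treated hyperk\"ahler branes on flat fibrations. Sis\'ak \cite{Si} developed T-duality for invariant branes on affine torus bundles, and showed that it exchanges $BAA$ and $BBB$-branes of the semi-flat metrics. The thesis \cite{Si} ends with the problem of passing from the semi-flat metric to the true one. The true metric is not explicit, and the semi-flat connection is not defined along the singular fibers.

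For true metrics the known results concern special branes. Hausel and Hitchin \cite{HH} identified the mirrors of certain upward flows in the Higgs moduli space in terms of universal bundles, and constructed hyperholomorphic connections on the latter. On elliptic K3 surfaces the statement follows from the spectral cover construction of Friedman, Morgan and Witten \cite{FMW}. In higher dimension, Markman \cite{Mar} and Beckmann \cite{Be} introduced atomic objects, and proved that stable atomic bundles are projectively hyperholomorphic. Bottini \cite{Bo} showed that the Poincar\'e sheaf turns suitable atomic Lagrangians into such bundles; see also Guo and Liu \cite{GL} and Hartlieb and Shah \cite{HS}. Atomicity is a strong condition. For a Lagrangian $L\subset X$ it forces the restriction $H^2(X)\to H^2(L)$ to have rank one \cite[Theorem 1.8]{Be}.

In this paper we treat arbitrary Lagrangians which dominate the base of a compact integrable system, and we also go in the opposite direction. Let $\pi:X\to B$ and $\hat\pi:\hX\to B$ be Lagrangian fibrations of projective hyperk\"ahler manifolds over $B=\PP^n$. We assume that they are \emph{T-dual}: a Cohen--Macaulay Poincar\'e sheaf induces an equivalence $\Phi:D^b(X)\to D^b(\hX)$. Such pairs exist in every dimension (Example \ref{example}). Let $f$ be the pullback of the hyperplane class, fix a K\"ahler class $\omega$ on $\hX$, and let
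\[
g_t=\text{the Ricci-flat metric on $\hX$ in the class }\ \omega_t=\omega+tf,\qquad t\ge0.
\]
As $t$ grows, the fibers become small compared to the base.

We allow $B$-fields $b\in H^{1,1}(X,\R)$ and $\hb\in H^{1,1}(\hX,\R)$. In Section \ref{sec:mirror} we define a mirror map which computes $b$ from $(\omega,\hb)$. A unitary connection is \emph{$\hb$-hyperholomorphic} if $\frac{i}{2\pi}F-\hb\cdot\mathrm{Id}$ has type $(1,1)$ in all complex structures. A $BAA$-brane for $b$ is a polystable Cohen--Macaulay sheaf with Lagrangian support whose Mukai vector is $e^b$ times its fundamental class (Definition \ref{def:BAA}). On a smooth Lagrangian $L$ which is finite over $B$, this means a projectively flat unitary bundle of slope $b|_L+\frac12c_1(K_L)$. For $b|_L=0$ and $L$ spin, it is $K_L^{1/2}$ tensored with a unitary local system. Our first result constructs the connections.

\begin{thm}[Theorem \ref{thm:A}]
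Let $\cF$ be a $BAA$-brane whose support is finite over $B$. Then $\Phi(\cF)$ is a vector bundle, and it has a $\hb$-hyperholomorphic connection for $g_t$ whenever $t>t_0$. The number $t_0$ depends only on the homology class of $\cF$. If the components of the support are only assumed to dominate $B$, the same holds for a reflexive sheaf which agrees with $\Phi(\cF)$ outside codimension three.
\end{thm}

The proof starts from Taelman's theorem \cite{Ta} that $\Phi$ respects the Looijenga--Lunts--Verbitsky algebra. We observe that the Mukai vector of any $BAA$-brane is annihilated by a copy of $\so(3,1)$. T-duality carries this copy to the algebra generated by the quaternionic $\mathfrak{su}(2)$'s of the metrics $g_t$. Stability of the transform for large $t$ follows the method of \cite{FMW}, the uniform threshold adapts an estimate of O'Grady \cite{OG}, and the connection then comes from Verbitsky's criterion \cite{V1}.

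Our second result says that the construction produces all hyperholomorphic bundles which survive the limit.

\begin{thm}[Theorem \ref{thm:B}]
Let $E$ be a holomorphic bundle on $\hX$ which is $\hb$-hyperholomorphic for $g_t$ for an unbounded set of $t$. Then the complex $\Phi^{-1}(E)$ is a single Cohen--Macaulay sheaf with Lagrangian support, and it is a $BAA$-brane.
\end{thm}

Here we test $E$ against the T-duals of space-filling coisotropic branes and apply a vanishing theorem of Verbitsky \cite{V4}. Testing against transforms of ample line bundles is an idea from Hacon's proof of generic vanishing \cite{Ha}. Maulik, Shen and Yin \cite{MSY} proved the Cohen--Macaulay property for the transforms of the bundles $\Omega^k$ over the relative Picard space, by another method. Together the two theorems give the expected equivalence.

\begin{thm}[Theorem \ref{thm:C}]
The functor $\Phi$ is an equivalence from the category of $BAA$-branes which are finite over $B$ to the category of bundles which are flat on the fibers and $\hb$-hyperholomorphic for all large $t$. For each homology class, it is a bijection between such branes and such bundles for any single metric $g_t$ with $t>t_0$.
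\end{thm}

As a consequence, the derived endomorphism algebra of any finite collection of finite $BAA$-branes is formal (Corollary \ref{cor:formal}). Mladenov \cite{Ml} proved formality on general holomorphic symplectic manifolds for smooth Lagrangians with clean intersections. In our setting neither of these two conditions is needed.

Our proofs use compactness, so they do not cover the Higgs moduli spaces of the original conjecture. Section \ref{sec:concl} lists what else remains open.

\paragraph{Organization of the paper.}
Section \ref{sec:dual} introduces T-dual pairs and the mirror map. Section \ref{sec:branes} defines the two kinds of branes and compares their charges. In Section \ref{sec:BAA} we T-dualize Lagrangian and space-filling $BAA$-branes. In Section \ref{sec:BBB} we T-dualize $BBB$-branes, prove the equivalence and give examples.

\section{T-dual Lagrangian fibrations}\label{sec:dual}

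In this section we first collect the elementary properties of the transform. We then recall how it acts on cohomology, and use this to define the mirror map.

\subsection{Poincar\'e sheaves}

By a hyperk\"ahler manifold we mean a projective irreducible holomorphic symplectic manifold of complex dimension $2n$. We write $\sigma$ for its symplectic form, $q$ for the integral Beauville--Bogomolov form, and $\Sigma=\langle\mathrm{Re}\,\sigma,\mathrm{Im}\,\sigma\rangle\subset H^2(X,\R)$. The Mukai vector of a complex is $v(\cK)=\ch(\cK)\sqrt{\td}$.

Let $\pi:X\to B=\PP^n$ be a Lagrangian fibration with fibers $X_s$. Then $q(f)=0$, and $f^n$ is the class of a fiber. By Matsushita \cite{Mat1,Mat2}, every component of every fiber is Lagrangian, so $\pi$ is flat. Moreover, the restriction of $H^2(X,\R)$ to a smooth fiber has rank one, with kernel $f^\perp$. For a K\"ahler class $\omega$ and $\xi\in H^2(X,\R)$, the Fujiki relation gives
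\begin{equation}\label{fujiki}
\begin{gathered}
\int\xi\,\omega^{2n-1}=C_1\,q(\omega)^{n-1}q(\xi,\omega),\qquad
\int_{X_s}\xi\,\omega^{n-1}=C_2\,q(f,\omega)^{n-1}q(\xi,f),\\
\int\xi^2\omega^{2n-2}=C_3\,q(\omega)^{n-1}q(\xi)\quad\text{if }q(\xi,\omega)=0,
\end{gathered}
\end{equation}
with positive constants $C_i$. So slopes on $X$ are measured by $q(\cdot,\omega)$, and slopes on the general fiber by $q(\cdot,f)$.

\begin{definition}
Two Lagrangian fibrations $\pi:X\to B$ and $\hat\pi:\hX\to B$ are \emph{T-dual} if we are given a maximal Cohen--Macaulay sheaf $\cP$ on $X\times_B\hX$ with the following properties.
\begin{enumerate}
\item For $s$ in a dense open subset of $B$, the fibers $X_s$ and $\hX_s$ are dual abelian varieties, and $\cP$ restricts to the Poincar\'e line bundle tensored with line bundles from the two factors.
\item The functor $\Phi=R\hat p_*(p^*(\cdot)\otimes\cP):D^b(X)\to D^b(\hX)$ is an equivalence. Here $p$ and $\hat p$ are the projections.
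\end{enumerate}
\end{definition}

We fix such a pair. Since $\cP$ is maximal Cohen--Macaulay, it is flat over $X$ and over $\hX$. Its restrictions $P_x=\Phi(\cO_x)$ for $x\in X$ and $P_y$ for $y\in\hX$ are Cohen--Macaulay sheaves of dimension $n$. By duality, $\Phi^{-1}=Rp_*(\hat p^*(\cdot)\otimes\cQ)[n]$, where $\cQ=\cH om(\cP,\cO)\otimes\cO_B(n+1)$ is again maximal Cohen--Macaulay. Both functors commute with tensoring by complexes pulled back from $B$.

\begin{definition}
A bundle $E$ on $\hX$ is \emph{flat on the fibers} if, for every $s\in B$, the restriction $E|_{\hX_s}$ is an iterated extension of sheaves $P_x$ with $x\in X_s$.
\end{definition}

On a general fiber this says that $E$ is an iterated extension of flat line bundles, up to a fixed twist. The following lemma is standard; compare \cite{Bo}.

\begin{lemma}\label{lem:finite}
Let $\cG$ be a coherent sheaf on $X$ and let $U\subset B$ be open.
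\begin{enumerate}
\item The sheaves $\cH^j(\Phi\cG)$ vanish for $j<0$. They vanish over $U$ if the fibers of $\mathrm{Supp}\,\cG$ over $U$ have dimension less than $j$.
\item If $\cG$ is finite and flat over $U$, then over $U$ the transform $\Phi\cG$ is a vector bundle which is flat on the fibers.
\item If $E$ is flat on the fibers, then the support of $\Phi^{-1}E$ is finite over $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
By flatness of $\cP$, the complex $\Phi\cG$ is the derived direct image of a sheaf. This gives 1. For $s\in B$ we have
\[
\Phi(\cG)\otimes^L\hat\pi^*\cO_s\cong\Phi(\cG\otimes^L\pi^*\cO_s).
\]
In case 2, the right side is an iterated extension of sheaves $P_x$, so it is a Cohen--Macaulay sheaf of dimension $n$. Hence local coordinates at $s$ form a regular sequence on the sheaf $\Phi\cG$, and this sheaf has depth $2n$. It is therefore locally free. In case 3, the same formula for $\Phi^{-1}$ shows that $\Phi^{-1}E\otimes^L\pi^*\cO_s$ has finite length.
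\end{proof}

The class $c_1(P_x)$ on the general fiber is monodromy invariant. By Deligne's invariant cycle theorem and the rank one statement above, it is the restriction of a class $\tau\in\NS(\hX)_\Q$. The tangent and normal bundles of a smooth fiber are trivial, so for general $x$
\begin{equation}\label{vPx}
v(P_x)=e^\tau f^n.
\end{equation}

\subsection{The action on cohomology}

Let $\tilde H=\R\alpha\oplus H^2(X,\R)\oplus\R\beta$. We extend $q$ by declaring $\alpha$ and $\beta$ isotropic and orthogonal to $H^2$, with $q(\alpha,\beta)=-1$. For $\lambda\in H^2$ define $e_\lambda\in\so(\tilde H)$ by
\[
e_\lambda\alpha=\lambda,\qquad e_\lambda\mu=q(\lambda,\mu)\beta\ \ (\mu\in H^2),\qquad e_\lambda\beta=0,
\]
and write $e^\lambda=\exp(e_\lambda)$. A non-degenerate subspace $V\subset\tilde H$ defines a subalgebra $\so(V)$. Looijenga and Lunts \cite{LL} and Verbitsky \cite{V2} constructed an action of $\so(\tilde H)$ on $H^*(X,\R)$ with the following properties; see also \cite[\S3]{Ta}.

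\begin{enumerate}
\item[(L1)] The element $e_\lambda$ acts by cup product with $\lambda$. The line $\so\langle\alpha,\beta\rangle$ is spanned by the operator which is $k-2n$ on $H^k$. The line $\so(\Sigma)$ is spanned by the operator which is $i(j-k)$ on $H^{j,k}$.
\item[(L2)] The subalgebra $\so(H^2)$ acts by derivations. It acts in the standard way on $H^2$ and annihilates $\td$. For a K\"ahler class $\omega$, the subalgebra $\so(\Sigma\oplus\R\omega)$ is the Lie algebra of the group $SU(2)$ of unit quaternions of the Ricci-flat metric.
\item[(L3)] The subring $SH$ generated by $H^2$ is an irreducible module. It embeds equivariantly in $\Sym^n\tilde H$, with $1\mapsto\alpha^n/n!$.
\end{enumerate}

Under this embedding $f^{n-1}\mapsto\alpha f^{n-1}$ and $f^n\mapsto f^n$, and the class of a point goes to a multiple of $\beta^n$. We use two further results. The first is the atomicity of the structure sheaf \cite{Be,Mar}.

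\begin{enumerate}
\item[(L4)] There is $\kappa\in\Q$ such that the stabilizer of $\alpha+\kappa\beta$ in $\so(\tilde H)$ annihilates $\sqrt{\td}$.
\end{enumerate}

The second concerns the map $\Phi^H$ on cohomology, which satisfies $\Phi^Hv(\cK)=v(\Phi\cK)$. It preserves the Mukai pairing and the difference $j-k$ of Hodge degrees \cite[Chapter 5]{Hu}.

\begin{theorem}[Taelman {\cite[Theorems A and B, \S4]{Ta}}]\label{taelman}
There is a rational similitude $\varphi:\tilde H(X)\to\tilde H(\hX)$ such that $\Phi^Hg(\Phi^H)^{-1}=\varphi g\varphi^{-1}$ for all $g\in\so(\tilde H(X))$. The map $\Phi^H$ sends $SH(X)$ onto $SH(\hX)$, and there it is a non-zero multiple of $\Sym^n\varphi$.
\end{theorem}

By (L1), $\varphi(\Sigma)=\Sigma$. Both planes are positive, so after multiplying $\varphi$ by a real number we may assume that it is an isometry. Since $\Phi^H$ sends the class of a point to (\ref{vPx}), we have
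\begin{equation}\label{phibeta}
\varphi(\beta)\in\R\,e^\tau f=\R\,\big(f+q(\tau,f)\beta\big).
\end{equation}

\subsection{The mirror map}\label{sec:mirror}

Let $\omega$ be a K\"ahler class on $\hX$ and put $\Pi=\langle\omega,f\rangle$. Let $\hb\in H^{1,1}(\hX,\R)$ be a class which restricts to $c_1(P_x)$ on the general fiber, that is, $q(\hb-\tau,f)=0$. Then $e^{\hb}\Pi$ is a hyperbolic plane orthogonal to $\Sigma$, and it contains $\varphi(\beta)$ by (\ref{phibeta}). Its preimage under $\varphi$ is a hyperbolic plane containing $\beta$. The second isotropic line of this plane is spanned by $e^b\alpha$ for a unique $b\in H^{1,1}(X,\R)$.

\begin{definition}
We call $b$ the \emph{mirror} of $(\omega,\hb)$.
\end{definition}

We put $T=e^{-\hb}\,\Phi^H e^b$ on cohomology and $\psi=e^{-\hb}\varphi\,e^b$ on $\tilde H$. By construction
\begin{equation}\label{psi}
\psi\langle\alpha,\beta\rangle=\Pi,\qquad\psi(\Sigma)=\Sigma,\qquad\psi(\beta)\in\R f,\qquad\psi(f)\in\R\beta.
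\end{equation}
For the last statement, note that $\Phi$ commutes with $\otimes\,\cO_B(1)$, so $\psi$ commutes with $e_f$. The image of $e_f$ is $\langle f,\beta\rangle$. Hence $\psi(f)\in\langle f,\beta\rangle\cap\Pi^\perp=\R\beta$.

When the fibers are integral, the mirror map reaches all the algebraic $B$-fields one could expect.

\begin{lemma}\label{lem:onto}
Suppose that all fibers of $\hat\pi$ are integral. Then every $b\in\NS(X)_\R$ which restricts to $-c_1(P_y)$ on the general fiber is the mirror of some $(\omega,\hb)$.
\end{lemma}
\begin{proof}
The argument for (\ref{phibeta}), applied to $\Phi^{-1}$, gives $\varphi^{-1}(\beta)\in\R\,e^bf$. So the plane $\varphi(e^b\langle\alpha,\beta\rangle)$ is orthogonal to $\beta$. Since $\varphi$ is a multiple of a rational map preserving $\Sigma$, this plane lies in $\NS(\hX)_\R\oplus\R\beta$. It is non-degenerate, so it equals $e^{\hb}\Pi$ for a hyperbolic plane $\Pi\subset\NS(\hX)_\R$ and some $\hb\in\Pi$. By (\ref{phibeta}), $f\in\Pi$ and $q(\hb-\tau,f)=0$.

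Choose an ample class $h$. Then $\Pi=\langle h+\xi,f\rangle$ with $\xi\in f^\perp$. A rational class in $\NS\cap f^\perp$ is numerically trivial on the general fiber. As the fibers are integral, it is numerically trivial on every fiber \cite[\S9.6]{Kl}. Thus $h+\xi$ is a convex combination of rational relatively ample classes, and $\omega=h+\xi+tf$ is ample for large $t$.
\end{proof}

From now on we fix $(\omega,\hb)$ and its mirror $b$.

\section{Branes}\label{sec:branes}

In this section we define $BAA$ and $BBB$-branes, and show that T-duality exchanges the conditions which they impose on cohomology classes.

\subsection{$BAA$-branes}

For a sheaf $\cG$ on $X$ of dimension at most $n$, let $[\cG]\in H^{2n}(X)$ be the class of its $n$-dimensional cycle. It is the component of $v(\cG)$ in degree $2n$, and the lower components vanish. We put
\[
r(\cG)=\int_X[\cG]\,f^n,\qquad d(\cG)=\int_Xe^{-b}v(\cG)\,f^{n-1}.
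\]
The number $r(\cG)$ is the length of $\cG$ on the general fiber. If $\dim\cG<n$, then $d(\cG)\ge0$ because $f$ is nef.

\begin{definition}\label{def:BAA}
A \emph{Lagrangian brane} is a Cohen--Macaulay sheaf $\cF$ of dimension $n$ with Lagrangian support such that $v(\cF)=e^b[\cF]$. It is \emph{stable} if $r(\cF)>0$ and $d(\cG)<0$ for every subsheaf $\cG$ with $0<r(\cG)<r(\cF)$. A \emph{$BAA$-brane} is a direct sum of stable Lagrangian branes. It is \emph{horizontal} if every component of its support maps onto $B$, and \emph{finite} if its support is finite over $B$.
\end{definition}

A Lagrangian brane has $d(\cF)=0$. So in the finite case, stability is slope stability for the class $f$, which is ample on the support. The next proposition compares the definition with the usual one.

\begin{proposition}\label{prop:classical}
Let $L$ be a compact connected complex manifold, and let $\nu:L\to X$ be a generically injective holomorphic Lagrangian immersion with $\pi\nu$ surjective.
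\begin{enumerate}
\item Let $W$ be a holomorphic bundle on $L$ with an irreducible projectively flat unitary connection, such that $c_1(W)/\rk W=\nu^*b+\frac12c_1(K_L)$. Then $\nu_*W$ is a stable horizontal brane.
\item If $\pi\nu$ is finite, then every stable Lagrangian brane of the form $\nu_*W$, with $W$ coherent, arises in this way.
\end{enumerate}
\end{proposition}
\begin{proof}
The normal bundle of $\nu$ is $\Omega_L$, and $\td(T_L)/\td(\Omega_L)=e^{-c_1(K_L)}$. So for every coherent sheaf $W$ on $L$, the Grothendieck--Riemann--Roch theorem gives
\begin{equation}\label{grr}
e^{-b}v(\nu_*W)=\nu_*\big(\ch(W)\,e^{-\nu^*b-\frac12c_1(K_L)}\big).
\end{equation}

1. We have $\ch(W)=\rk W\cdot e^{c_1(W)/\rk W}$, so $\nu_*W$ is a Lagrangian brane. Saturating a subsheaf does not decrease $d$, and a saturated subsheaf of $\nu_*W$ is $\nu_*W'$ for a saturated $W'\subset W$. By (\ref{grr}),
\[
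d(\nu_*W')=\int_L\Big(c_1(W')-\frac{\rk W'}{\rk W}\,c_1(W)\Big)f^{n-1}.
\]
Pass to a modification of $L$ on which $W'$ extends to a subbundle. This does not change the integral. Represent $f$ by the pullback of the Fubini--Study form, which is semipositive, and positive on a dense Zariski open set. By the Chern--Weil formula the integral is non-positive. It vanishes only if the second fundamental form of $W'$ vanishes on that set. In that case the orthogonal projection onto $W'$ is a parallel section of the flat bundle $\mathrm{End}\,W$ on a dense Zariski open set. It extends to $L$, so $W'=0$ or $W'=W$ by irreducibility.

2. The sheaf $W$ is Cohen--Macaulay, hence locally free, and it is slope stable for the ample class $\nu^*f$. Let $m=\rk W$, $\xi=c_1(W)/m-\nu^*b-\frac12c_1(K_L)$ and $\Delta=c_1(W)^2-2m\ch_2(W)$. By (\ref{grr}), $\int_L\xi f^{n-1}=0$ and, if $n\geq2$,
\[
m^2\int_L\xi^2f^{n-2}=\int_L\Delta f^{n-2}.
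\]
The left side is non-positive by the Hodge index theorem, and the right side is non-negative by the Bogomolov inequality. So $\xi=0$, and the Hermitian--Einstein connection on $W$ \cite{UY} is projectively flat.
\end{proof}

\subsection{$BBB$-branes}

Let $g$ be a hyperk\"ahler metric on $\hX$, with complex structures $I,J,K$, where $I$ is the given one. We represent a class $c\in H^{1,1}(\hX,\R)$ by its harmonic form, and write $\ch^c=e^{-c}\ch$ and $c_1^c=c_1-\rk\cdot c$. A two-form is $SU(2)$-invariant if and only if it has type $(1,1)$ for both $I$ and $J$. Such forms are primitive.

\begin{definition}
A holomorphic bundle $E$ is \emph{$c$-hyperholomorphic} for $g$ if it has a Hermitian metric for which $\Theta=\frac{i}{2\pi}F-c\cdot\mathrm{Id}$ is $SU(2)$-invariant. For a reflexive sheaf we require this on the locally free locus, and we require $F$ to be square integrable.
\end{definition}

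For $c=0$ this is the usual notion. If $E_1$ and $E_2$ are $c$-hyperholomorphic, then $E_1^\vee\otimes E_2$ is hyperholomorphic in the usual sense. A $c$-hyperholomorphic bundle is Hermitian--Einstein. So it is an orthogonal sum of stable $c$-hyperholomorphic bundles, and by Chern--Weil theory $\ch^c(E)$ is $SU(2)$-invariant.

The converse is Verbitsky's criterion \cite{V1,V3}. We need a version with an extra cycle, so we include his argument.

\begin{proposition}\label{prop:criterion}
Let $E$ be a polystable reflexive sheaf and let $Z$ be an effective cycle of codimension two. Suppose that $c_1^c(E)$ and $\ch_2^c(E)-[Z]$ are $SU(2)$-invariant. Then $E$ is $c$-hyperholomorphic, and $\sigma$ is non-degenerate on the smooth locus of each component of $Z$.
\end{proposition}
\begin{proof}
By Bando and Siu \cite{BS}, $E$ has a Hermitian--Einstein metric with square integrable curvature. Since $c_1^c(E)$ is invariant, it has degree zero, so $\Theta$ is $\omega_I$-primitive. It is $\omega_J$-primitive because it has type $(1,1)$ for $I$. The form $\frac12\tr\Theta^2$ defines a closed current representing $\ch_2^c(E)$; for reflexive sheaves see \cite[\S3]{SW}.

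For $\gamma\in H^4$ put $\delta(\gamma)=\int\gamma\,(\omega_J^{2n-2}-\omega_I^{2n-2})$. This vanishes on invariant classes, since an element of $SU(2)$ takes $\omega_I$ to $\omega_J$. Write $\Theta=\Theta^++\Theta^-$, where $\Theta^+$ has type $(1,1)$ and $\Theta^-$ has type $(2,0)+(0,2)$ for $J$. The Hodge--Riemann relations give, pointwise,
\[
\tr\Theta^2\,\omega_J^{2n-2}=(2n-2)!\,(|\Theta^-|^2-|\Theta^+|^2)\,\mathrm{vol},\qquad
\tr\Theta^2\,\omega_I^{2n-2}=-(2n-2)!\,|\Theta|^2\,\mathrm{vol}.
\]
Therefore
\[
0=\delta(\ch_2^c(E)-[Z])=(2n-2)!\,\|\Theta^-\|^2+\int_Z\big(\omega_I^{2n-2}-\omega_J^{2n-2}\big).
\]
The last term is non-negative by Wirtinger's inequality, so both terms vanish. Hence $\Theta$ is invariant, and the tangent spaces of $Z$ are complex for both $I$ and $J$. The form $\sigma$ is non-degenerate on such subspaces.
\end{proof}

\subsection{Charges under T-duality}

Consider the two copies of $\so(3,1)$ given by
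\[
\mathfrak s=\so(\Sigma\oplus\langle\alpha,\beta\rangle)\ \text{ on }X,\qquad\hat{\mathfrak s}=\so(\Sigma\oplus\Pi)\ \text{ on }\hX.
\]
The following proposition is the central observation of the paper.

\begin{proposition}\label{prop:charges}
For $\cK\in D^b(X)$ the following are equivalent.
\begin{enumerate}
\item The class $u=e^{-b}v(\cK)$ lies in $H^{2n}(X)$, and $\sigma\cup u=0$.
\item The class $\ch^{\hb}(\Phi\cK)$ is annihilated by $\hat{\mathfrak s}$.
\item The class $\ch^{\hb}(\Phi\cK)$ is invariant under the group $SU(2)$ of $g_t$ for every $t\geq0$.
\item The same holds for two different values of $t$.
\end{enumerate}
In particular, they hold if $\cK$ is a Lagrangian brane.
\end{proposition}
\begin{proof}
We claim that 1 holds if and only if $\mathfrak s$ annihilates $u$. The complexification of $\mathfrak s$ has a Borel subalgebra spanned by $\so\langle\alpha,\beta\rangle$, $\so(\Sigma)$, $e_\sigma$ and $e_{\bar\sigma}$. The class $u$ is real and is a sum of classes of type $(k,k)$. So by (L1), condition 1 says exactly that this Borel subalgebra annihilates $u$. A highest weight vector of weight zero in a finite-dimensional representation is invariant, and the claim follows.

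By Theorem \ref{taelman} and (\ref{psi}), we have $T\mathfrak sT^{-1}=\hat{\mathfrak s}$. Moreover $Tu=\ch^{\hb}(\Phi\cK)\sqrt{\td}$, and $\hat{\mathfrak s}$ acts by derivations which annihilate $\td$. So 1 and 2 are equivalent. The algebra $\hat{\mathfrak s}$ contains all the algebras $\so(\Sigma\oplus\R\omega_t)$ and is generated by any two of them. By (L2), this proves the remaining equivalences.

For a Lagrangian brane, $u$ is the class of a Lagrangian cycle. The form $\sigma$ vanishes on a resolution of each component, so $\sigma\cup u=0$.
\end{proof}

T-duality also identifies the two notions of slope.

\begin{lemma}\label{lem:degree}
Let $\cG$ be a sheaf on $X$ of dimension at most $n$. Then
\[
\rk\Phi\cG=r(\cG),\qquad q\big(c_1^{\hb}(\Phi\cG),f\big)=0,\qquad q\big(c_1^{\hb}(\Phi\cG),\omega_t\big)=q(f,\omega)\,d(\cG).
\]
\end{lemma}
\begin{proof}
On a general fiber, $\Phi\cG$ is an iterated extension of $r(\cG)$ line bundles $P_x$. This gives the first two equalities.

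Let $u=e^{-b}v(\cG)$. Up to sign, $d(\cG)$ is the Mukai pairing of $u$ with $f^{n-1}$, and hence of $Tu$ with $Tf^{n-1}$. By Theorem \ref{taelman} and (\ref{psi}), the class $Tf^{n-1}\in SH$ corresponds to a non-zero multiple of $\psi(\alpha)\beta^{n-1}$. So it has degree $4n-2$. For $\lambda\in H^2$ we have $e_\lambda(\psi(\alpha)\beta^{n-1})=q(\lambda,\psi(\alpha))\beta^n$. Thus $d(\cG)$ is a fixed non-zero multiple of $q(c_1^{\hb}(\Phi\cG),\psi(\alpha))$.

Now $\psi(\alpha)$ lies in $\Pi$ and is not a multiple of $f$. By the second equality we get
\[
q\big(c_1^{\hb}(\Phi\cG),\omega_t\big)=C\,d(\cG),
\]
with $C$ independent of $\cG$ and $t$. To find $C$, take $\cG$ with $r(\cG)>0$ and tensor it with $\cO_B(1)$. The left side increases by $r(\cG)\,q(f,\omega)$, and $d(\cG)$ increases by $r(\cG)$.
\end{proof}

\section{T-duality of $BAA$-branes}\label{sec:BAA}

We begin this section with three lemmas on stability. We then construct the hyperholomorphic connections, first for Lagrangian branes and afterwards for space-filling ones.

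\subsection{Stability for small fibers}

Let $E$ be a torsion-free sheaf of rank $r$ on $\hX$. For a subsheaf $E'$ of rank $0<r'<r$ we put
\[
\xi(E')=r\,c_1(E')-r'c_1(E)\in\NS(\hX).
\]
Then $E$ is $\omega_t$-stable if and only if $q(\xi(E'),\omega_t)<0$ for all such $E'$.

Embed $E$ in a sum of copies of a line bundle $N$. Taking determinants shows that $r'c_1(N)-c_1(E')$ is effective. There are only finitely many effective classes of bounded $\omega$-degree, and $f$ is nef. This has two consequences.
\begin{enumerate}
\item[(B1)] The numbers $q(\xi(E'),\omega)$ are bounded above.
\item[(B2)] For a compact interval of $t\geq0$, only finitely many classes $\xi(E')$ satisfy $q(\xi(E'),\omega_t)\ge-1$ somewhere on the interval.
\end{enumerate}

\begin{lemma}\label{lem:adiabatic}
Suppose that every saturated $E'$ satisfies $q(\xi(E'),f)\le0$, and that $q(\xi(E'),\omega)<0$ in the case of equality. Then $E$ is $\omega_t$-stable for all large $t$.
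\end{lemma}
\begin{proof}
If $q(\xi(E'),f)\neq0$, then it is at most $-1$. Now use (B1).
\end{proof}

The next lemma makes the threshold uniform. O'Grady \cite{OG} proved such statements for modular sheaves. We only need invariance under $\hat{\mathfrak s}$.

\begin{lemma}\label{lem:walls}
Fix a rank $r$ and classes $c_1,\ch_2$ such that $c_1^{\hb}$ and $\ch_2^{\hb}$ are annihilated by $\hat{\mathfrak s}$. There is $t_0\geq0$ with the following property. If a reflexive sheaf with these invariants is $\omega_t$-polystable for one $t>t_0$, then it is $\omega_t$-polystable for all $t>t_0$.
\end{lemma}
\begin{proof}
The discriminant $\Delta=c_1^2-2r\ch_2$ is unchanged by the twist, so $\hat{\mathfrak s}$ annihilates it. The polynomial $\lambda\mapsto\int\Delta\lambda^{2n-2}$ on $\Sigma\oplus\Pi$ is then $\hat{\mathfrak s}$-invariant. Hence it is a constant multiple of $q(\lambda)^{n-1}$.

Suppose that $E$ is $\omega_t$-semistable and that $E'\subset E$ has the same slope. Saturating $E'$ does not change $\xi=\xi(E')$, so we may assume that $E''=E/E'$ is torsion-free, of rank $r''$. We have
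\[
\frac{\Delta(E)}{r}=\frac{\Delta(E')}{r'}+\frac{\Delta(E'')}{r''}-\frac{\xi^2}{rr'r''}.
\]
Both $E'$ and $E''$ are semistable, so they satisfy the Bogomolov inequality \cite{BS}. By (\ref{fujiki}) we get $-q(\xi)\le C$, where $C$ depends only on $r$ and $\Delta$. The form $q$ is negative definite on $\omega_t^\perp\cap H^{1,1}$, and the projection of $f$ to this space has square $-q(f,\omega)^2/q(\omega_t)$. By the Cauchy--Schwarz inequality,
\[
q(\xi,f)^2\le C\,\frac{q(f,\omega)^2}{q(\omega_t)}.
\]
Choose $t_0$ so that the right side is less than $1$ for $t>t_0$. For such $t$ the integer $q(\xi,f)$ vanishes. So $E'$ has the same slope as $E$ for \emph{every} value of the parameter.

By (B2), it follows that the set of $t>t_0$ for which $E$ is semistable is open. It is also closed, so it is either empty or everything. In the second case, the subsheaves with the same slope as $E$ do not depend on $t$. So a decomposition into stable summands for one $t>t_0$ is such a decomposition for all $t>t_0$.
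\end{proof}

Let $\eta$ be the generic point of $B$. The transform restricts to an equivalence between the generic fibers, which we denote by $\Phi_\eta$.

\begin{lemma}\label{lem:generic}
Let $\cF_\eta$ be a sheaf of finite length on $X_\eta$ and let $E_\eta=\Phi_\eta(\cF_\eta)$. Then $E_\eta$ is semistable. Its saturated subsheaves of the same slope are the transforms of the subsheaves of $\cF_\eta$.
\end{lemma}
\begin{proof}
Over the algebraic closure, $E_\eta$ is an iterated extension of line bundles $P_x$ of equal slope, so it is semistable. We show, by induction on the rank, that a saturated subsheaf $E'$ of the same slope is again such an extension.

Write $0\to P_x\to E_\eta\to\bar E\to0$. If $E'\cap P_x\neq0$, then $P_x\subset E'$ because $E'$ is saturated, and we apply induction to $E'/P_x\subset\bar E$. Otherwise $E'$ embeds in $\bar E$. Since $\bar E$ is semistable, $E'$ agrees with its saturation in $\bar E$ outside codimension two. Both sheaves are reflexive, so they are equal, and induction applies again.

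Therefore $\cG_\eta=\Phi_\eta^{-1}(E')$ is a sheaf of finite length. On such sheaves $\Phi_\eta$ is exact and faithful, so $\cG_\eta\to\cF_\eta$ is injective.
\end{proof}

\subsection{Lagrangian branes}

\begin{theorem}\label{thm:A}
Let $\cF$ be a horizontal $BAA$-brane, and let $E$ be the reflexive hull of $\cH^0(\Phi\cF)$. Then $E$ and $\Phi\cF$ agree outside a subset of codimension at least three. There is $t_0$, depending only on $[\cF]$, such that $E$ is $\hb$-hyperholomorphic for $g_t$ for all $t>t_0$. If $\cF$ is stable, then so is $E$ for large $t$. If $\cF$ is finite, then $E=\Phi\cF$ is a vector bundle which is flat on the fibers.
\end{theorem}
\begin{proof}
\emph{Step I. Comparison of $E$ and $\Phi\cF$.} Every component of the support has dimension $n$ and dominates $B$. So for $j\geq1$, the locus in $B$ where its fibers have dimension at least $j$ has codimension at least $j+1$. Let $B^\circ$ be the open set over which the support is finite. As $\cF$ is Cohen--Macaulay, it is flat over $B^\circ$. By Lemma \ref{lem:finite}, $\Phi\cF$ is a vector bundle over $B^\circ$, which is flat on the fibers. This proves the last assertion. The same lemma shows that $\cH^j(\Phi\cF)$ has codimension at least $j+1$ for $j\ge1$.

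The sheaf $\cH^0(\Phi\cF)$ is torsion-free. Indeed, its torsion lies over $B\setminus B^\circ$, so it is locally killed by a non-zero function on $B$. Such a function is not a zero divisor on $\cF$. By flatness it is not a zero divisor on $p^*\cF\otimes\cP$ or on its direct image.

It follows that
\begin{equation}\label{ch2}
c_1(\Phi\cF)=c_1(E),\qquad\ch_2(\Phi\cF)=\ch_2(E)-[Z],
\end{equation}
where $Z$ is the sum of the codimension two cycles of $E/\cH^0(\Phi\cF)$ and $\cH^1(\Phi\cF)$. The cycle $Z$ is effective and lies over $B\setminus B^\circ$.

\emph{Step II. Stability.} Assume that $\cF$ is stable, and let $E'\subset E$ be saturated of rank $0<r'<r$. By Lemma \ref{lem:generic}, $q(\xi(E'),f)\le0$. Suppose that equality holds. Then $E'_\eta=\Phi_\eta(\cG_\eta)$ for a subsheaf $\cG_\eta\subset\cF_\eta$. Let $\cG\subset\cF$ be the largest subsheaf which extends it.

No non-zero function on $B$ is a zero divisor on $\cG$ or on $\cF/\cG$. So both sheaves are finite and flat over an open set $U\subset B^\circ$ whose complement has codimension at least two. By Lemma \ref{lem:finite},
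\[
0\to\Phi\cG\to E\to\Phi(\cF/\cG)\to0
\]
is an exact sequence of vector bundles over $U$. There $\Phi\cG$ and $E'$ are saturated subsheaves which agree generically, so they are equal. As $\hat\pi$ is flat, we get $c_1(E')=c_1(\Phi\cG)$. Lemma \ref{lem:degree} and $d(\cF)=0$ now give
\[
q(\xi(E'),\omega)=r\,q\big(c_1^{\hb}(\Phi\cG),\omega\big)=r\,q(f,\omega)\,d(\cG)<0.
\]
By Lemma \ref{lem:adiabatic}, $E$ is $\omega_t$-stable for large $t$.

For a general $BAA$-brane we apply this to the stable summands. Their transforms all have the same slope by Lemma \ref{lem:degree}. So $E$ is $\omega_t$-polystable for large $t$.

\emph{Step III. The connection.} By Proposition \ref{prop:charges} and (\ref{ch2}), the classes $c_1^{\hb}(E)$ and $\ch_2^{\hb}(E)-[Z]$ are annihilated by $\hat{\mathfrak s}$. For large $t$, Proposition \ref{prop:criterion} shows that $\sigma$ is generically non-degenerate on each component of $Z$. Such a component has dimension $2n-2$ and lies over a subset of dimension at most $n-2$. It is therefore covered by components of fibers, which are isotropic of dimension $n$. This is impossible in a symplectic manifold of dimension $2n-2$. Hence $Z=0$, and $E$ agrees with $\Phi\cF$ outside codimension three.

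The rank, $c_1$ and $\ch_2$ of $E$ are now determined by $v(\cF)=e^b[\cF]$. Let $t_0$ be the number given by Lemma \ref{lem:walls} for these invariants. For all $t>t_0$ the sheaf $E$ is $\omega_t$-polystable, and it is $\hb$-hyperholomorphic by Proposition \ref{prop:criterion}.
\end{proof}

\subsection{Space-filling branes}

Let $A$ be a line bundle on $X$ such that $a=c_1(A)-b$ is a K\"ahler class. The Ricci-flat form in the class $a$ makes $(X,A)$ a space-filling coisotropic $BAA$-brane in the sense of \cite[Chapter 3]{Si}, for the symplectic form normalized by $q(\mathrm{Re}\,\sigma)=q(a)$. We call $A$ \emph{sufficiently ample} if $a$ is K\"ahler and $\Phi(A)$ is a vector bundle. By Serre vanishing and the flatness of $\cP$, this holds for all high powers of an ample line bundle.

The next proposition is an instance of the theory of atomic bundles \cite{Be,Mar}. We need to keep track of the sign in it.

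\begin{proposition}\label{prop:space}
Let $A$ be sufficiently ample, let $G=\Phi(A)$, and put $\mu=c_1^{\hb}(G)/\rk G$. Then $q(\mu,f)<0$. For all large $t$, the bundle $G$ has a Hermitian metric with
\[
\frac{i}{2\pi}F_G-\hb\cdot\mathrm{Id}=\frac{q(\mu,\omega_t)}{q(\omega_t)}\,\omega_t\cdot\mathrm{Id}+(\text{an $SU(2)$-invariant form}).
\]
\end{proposition}
\begin{proof}
On a general fiber, $G$ is the Fourier transform of a line bundle $M$, tensored with a line bundle of class $\hb|_{\hX_s}$. By (\ref{psi}) we have $\varphi^{-1}(\beta)\in\R\,e^bf$, so $b$ restricts to $-c_1(P_y)$, as in Lemma \ref{lem:onto}. Hence $c_1(M)=a|_{X_s}$, and $M$ is ample. By Mukai \cite[Proposition 3.11]{Mu}, the transform of $M$ is simple, and its pullback by an isogeny is a sum of copies of $M^{-1}$. It is thus polystable and simple, hence stable, and it has negative slope. So $q(\mu,f)<0$, and $G$ is $\omega_t$-stable for large $t$ by Lemma \ref{lem:adiabatic}.

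By (L4), the class $e^{-\hb}v(G)=T(e^a\sqrt{\td})$ is annihilated by the stabilizer of
\begin{equation}\label{w}
w=\psi\big(e^a(\alpha+\kappa\beta)\big).
\end{equation}
By (\ref{psi}), $q(w,\beta)$ is a non-zero multiple of $q(a,f)>0$. So $w$ is a multiple of $e^{\mu'}(\alpha+\kappa'\beta)$ for some $\mu'\in H^2$ and $\kappa'\in\R$. Consequently $\so(H^2)$ annihilates $\ch^{\hb+\mu'}(G)$. In degree two this says that $\mu'=\mu$.

By Proposition \ref{prop:criterion}, $G$ is $(\hb+\mu)$-hyperholomorphic for large $t$. Finally, the harmonic form $\mu$ is the sum of the stated multiple of $\omega_t$ and a primitive harmonic $(1,1)$-form. The latter is $SU(2)$-invariant.
\end{proof}

This also explains the meaning of $t$ on the side of $X$. For $\ell\in\R$ define $t(\ell)$ by
\[
\psi\big(\alpha-(\tfrac{\ell}{2}+\kappa)\beta\big)\in\R\,\big(\omega+t(\ell)f\big).
\]
Write $\psi(\alpha)=x\omega+yf$ and $\psi(\beta)=zf$. Then $xz\,q(\omega,f)=-1$, so $t(\ell)$ is an affine function with positive slope $-z/2x$. Thus small fibers on $\hX$ correspond to large symplectic volume on $X$.

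\begin{corollary}
Let $A$ be sufficiently ample and let $A_m=A\otimes\cO_B(m)$. For large $m$, the T-dual $\Phi(A_m)$ of the space-filling brane $(X,A_m)$ is $\hb$-hyperholomorphic for $g_t$ with $t=t\big(q(a+mf)\big)$.
\end{corollary}
\begin{proof}
We have $\Phi(A_m)=G\otimes\cO_B(m)$, so Proposition \ref{prop:space} applies to $A_m$ for a range of $t$ which does not depend on $m$. For large $m$, the number $t(q(a+mf))$ lies in this range. For any class $a'$, the vector $e^{a'}(\alpha+\kappa\beta)$ is orthogonal to $\alpha-(\frac12q(a')+\kappa)\beta$. So the vector (\ref{w}) of $A_m$ is orthogonal to $\omega_t$. This means that the coefficient of $\omega_t$ in Proposition \ref{prop:space} vanishes.
\end{proof}

\section{T-duality of $BBB$-branes}\label{sec:BBB}

In this section we go in the opposite direction. A priori, the inverse transform of a hyperholomorphic bundle is a complex whose support could be large. We exclude this by a vanishing theorem, and then deduce the equivalence of categories.

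\subsection{The inverse transform}

The following is a form of Verbitsky's vanishing theorem \cite{V4}.

\begin{lemma}\label{lem:vanishing}
Let $W$ be a Hermitian holomorphic bundle on $(\hX,g_t)$ such that $\frac{i}{2\pi}F_W=\lambda\,\omega_t\cdot\mathrm{Id}+\Theta$, where $\lambda<0$ is constant and $\Theta$ is $SU(2)$-invariant. Then $H^j(\hX,W)=0$ for $j<n$.
\end{lemma}
\begin{proof}
The metric is Ricci-flat. So on $W$-valued $(0,j)$-forms the Weitzenb\"ock formula reads
\[
2\Delta_{\bar\partial}=\Box+C\lambda\,(j-n),\qquad\Box=\nabla^*\nabla+\mathcal R(\Theta),
\]
where $C>0$ and $\mathcal R(\Theta)$ is the Clifford action of the invariant part of the curvature. Invariant two-forms make up $\mathfrak{sp}(n)\subset\mathfrak{su}(2n)$. They act on $\Lambda^{0,*}$ by derivations which annihilate $\bar\sigma$. As $\bar\sigma$ is parallel, $\Box$ commutes with $\bar\sigma\wedge$.

Let $\zeta\neq0$ be a harmonic $(0,j)$-form with $j<n$. Then $\Box\zeta=C\lambda(n-j)\zeta$. The $(0,2n-j)$-form $\zeta'=\bar\sigma^{n-j}\wedge\zeta$ is non-zero, and it satisfies $\Delta_{\bar\partial}\zeta'=C\lambda(n-j)\zeta'$. This is a negative eigenvalue, which is impossible.
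\end{proof}

\begin{theorem}\label{thm:B}
Let $E$ be a holomorphic bundle on $\hX$ which is $\hb$-hyperholomorphic for $g_t$ for an unbounded set of $t$. Then $\Phi^{-1}(E)$ is a $BAA$-brane.
\end{theorem}
\begin{proof}
By the Krull--Schmidt theorem, each indecomposable summand of $E$ is stable and $\hb$-hyperholomorphic for the same values of $t$. So we may assume that $E$ is stable for these values. Put $\cK=\Phi^{-1}(E)$.

\emph{Step I. The dual of $\cK$ is a shifted sheaf.} The sheaf $\hat p^*E\otimes\cQ$ is flat over $X$, with fibers of dimension $n$. So $\cK$ is locally a complex of vector bundles in degrees $-n,\dots,0$, and $\cK^\vee$ is locally such a complex in degrees $0,\dots,n$.

Choose a sufficiently ample $A$ such that all the sheaves $\cH^j(\cK^\vee)\otimes A$ are globally generated and have no higher cohomology. With $G=\Phi(A)$ we get
\[
H^0\big(X,\cH^j(\cK^\vee)\otimes A\big)=\Ext^j_X(\cK,A)=H^j(\hX,E^\vee\otimes G).
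\]
Take $t$ in the given set so large that Proposition \ref{prop:space} applies and $q(\mu,\omega_t)<0$. The $B$-field cancels in $E^\vee\otimes G$, so this bundle satisfies the hypothesis of Lemma \ref{lem:vanishing}. Hence $\cH^j(\cK^\vee)=0$ for $j<n$. That is, $\cK^\vee=\mathcal M[-n]$ for a sheaf $\mathcal M$ of projective dimension at most $n$.

\emph{Step II. $\cK$ is a Lagrangian brane.} By Proposition \ref{prop:charges}, the class $u=e^{-b}v(\cK)$ lies in $H^{2n}$ and is killed by $\sigma$. In particular $\ch_k(\mathcal M)=0$ for $k<n$. A non-zero effective cycle has a non-zero class, so $\dim\mathcal M\le n$. On the other hand, $\mathcal M$ has depth at least $n$ at each closed point of its support. It is therefore Cohen--Macaulay of dimension $n$, and so is its dual $\cF=\cK=\mathcal Ext^n(\mathcal M,\cO_X)$.

Comparing the lowest terms gives $u=[\cF]$. If $n\geq2$, let $h$ be a K\"ahler form on $X$. Then $\int[\cF]\,\sigma\bar\sigma h^{n-2}=0$. On each component of the support the integrand is a positive multiple of $|\sigma|^2$ times the volume form. So $\sigma$ vanishes on every component, and the support is Lagrangian.

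\emph{Step III. Stability.} We have $r(\cF)=\rk E>0$. Let $\cG\subset\cF$ with $0<r(\cG)<r(\cF)$. By Lemma \ref{lem:finite}, $E'=\cH^0(\Phi\cG)$ is a subsheaf of $E$ of rank $r(\cG)$. The sheaf $\cH^1(\Phi\cG)$ is torsion, and the higher cohomology sheaves have codimension at least two. So $c_1(E')-c_1(\Phi\cG)$ is effective. By Lemma \ref{lem:degree} and the stability of $E$,
\[
q(f,\omega)\,d(\cG)=q\big(c_1^{\hb}(\Phi\cG),\omega_t\big)\le q\big(c_1^{\hb}(E'),\omega_t\big)<0.\qedhere
\]
\end{proof}

\subsection{The equivalence}

Let $\mathbf{BAA}$ be the full subcategory of $\mathrm{Coh}(X)$ formed by the finite $BAA$-branes. Let $\mathbf{BBB}$ be the full subcategory of $\mathrm{Coh}(\hX)$ formed by the bundles which are flat on the fibers and $\hb$-hyperholomorphic for $g_t$ for all large $t$.

\begin{theorem}\label{thm:C}
\begin{enumerate}
\item The transform $\Phi$ restricts to an equivalence $\mathbf{BAA}\to\mathbf{BBB}$. For branes $\cF_1,\cF_2$ with T-duals $E_1,E_2$ we have $\Ext^j_X(\cF_1,\cF_2)\cong H^j(\hX,E_1^\vee\otimes E_2)$, compatibly with composition.
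\item Let $\gamma\in H^{2n}(X)$ be the class of a Lagrangian cycle. There is $t_0$ such that for each $t>t_0$, the transform is a bijection between the isomorphism classes of
\begin{itemize}
\item finite $BAA$-branes with $[\cF]=\gamma$, and
\item bundles with Mukai vector $\Phi^H(e^b\gamma)$ which are flat on the fibers and $\hb$-hyperholomorphic for the single metric $g_t$.
\end{itemize}
\end{enumerate}
\end{theorem}
\begin{proof}
1. By Theorem \ref{thm:A}, $\Phi$ maps $\mathbf{BAA}$ to $\mathbf{BBB}$. By Theorem \ref{thm:B} and Lemma \ref{lem:finite}, $\Phi^{-1}$ maps $\mathbf{BBB}$ to $\mathbf{BAA}$. The statement on morphisms holds because $\Phi$ is a derived equivalence.

2. We may assume that the Mukai vector has positive rank, as otherwise both sets are empty. By the proof of Proposition \ref{prop:charges}, $\hat{\mathfrak s}$ annihilates the twisted Chern character of any bundle with this Mukai vector. Take $t_0$ from Lemma \ref{lem:walls}. A bundle which is $\hb$-hyperholomorphic for one $t>t_0$ is polystable for all $t>t_0$. By Proposition \ref{prop:criterion} it is then $\hb$-hyperholomorphic for all $t>t_0$. Now apply 1.
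\end{proof}

We can use the equivalence to transport properties of hyperholomorphic bundles to Lagrangians.

\begin{corollary}\label{cor:formal}
Let $\cF_1,\dots,\cF_m$ be finite $BAA$-branes. Then the differential graded algebra $R\mathrm{End}(\bigoplus_i\cF_i)$ is formal. Moreover, there is a natural operator of degree two on the groups $\Ext^*(\cF_i,\cF_k)$ whose $j$-th power is an isomorphism $\Ext^{n-j}\to\Ext^{n+j}$.
\end{corollary}
\begin{proof}
Let $E=\bigoplus_i\Phi(\cF_i)$. For large $t$ the bundle $\mathrm{End}\,E$ is hyperholomorphic. A Fourier--Mukai equivalence lifts to differential graded enhancements, so our algebra is quasi-isomorphic to the Dolbeault algebra of $\mathrm{End}\,E$. This algebra is formal by Meazzini and Onorati \cite{MO}. The operator is $\bar\sigma\wedge$ on $\hX$. It has the stated property by \cite{V1}, or by the proof of Lemma \ref{lem:vanishing} with $\lambda=0$.
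\end{proof}

\begin{example}\label{example}
Let $(S,H)$ be a polarized K3 surface with $H^2=2n-2\geq2$, such that all curves in $B=|H|$ are integral. This holds if $H$ generates the Picard group. Let $\mathcal C\to B$ be the universal curve, and let $\overline{\mathrm{Pic}}{}^{\,k}$ be its compactified Picard scheme of degree $k$. We take
\[
X=\overline{\mathrm{Pic}}{}^{\,-1},\qquad\hX=\overline{\mathrm{Pic}}{}^{\,n}.
\]
Arinkin's Poincar\'e sheaf \cite{Ar} gives a twisted equivalence between these manifolds \cite[Proposition 2.1]{ADM}. (There $S$ has Picard rank one, which serves only to make the curves integral.) The twists are $\alpha_{-1}^{\,n}$ and $\alpha_n$, where $\alpha_k$ is the obstruction to a universal sheaf on $\overline{\mathrm{Pic}}{}^{\,k}$. Both vanish, because $\alpha_k^{\,k+1-n}=1$. So $X$ and $\hX$ are T-dual, and their fibers are integral.

The projection $\varpi:\mathcal C\to S$ is a $\PP^{n-1}$-bundle with $c_1(K_{\mathcal C})=\varpi^*H-nf$. The Abel--Jacobi map embeds $\mathcal C$ in $X$. Choose $b\in\NS(X)_\Q$ as in Lemma \ref{lem:onto}. After adding a multiple of $f$, we have $b|_{\mathcal C}=\varpi^*\lambda+\frac n2f$ with $\lambda\in\NS(S)_\Q$.

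Let $C\subset S$ be a smooth connected curve of genus at least two which is not in $|H|$, and put $L=\varpi^{-1}(C)$. Then $L$ is Lagrangian, because it has no holomorphic two-forms. It is finite over $B$ of degree $H\cdot C$, and
\[
b|_L+\tfrac12c_1(K_L)=\varpi^*\big(\lambda+\tfrac12(H+C)\big)\big|_L.
\]
Let $V$ be any stable bundle on $C$ of slope $(\lambda+\frac12(H+C))\cdot C$. By the Narasimhan--Seshadri theorem and Proposition \ref{prop:classical}, $\varpi^*V$ is a stable finite $BAA$-brane. Its T-dual is a $\hb$-hyperholomorphic bundle of rank $(H\cdot C)\rk V$.

For $C\in|kH|$ with $k\geq2$, the class $f$ and an ample class of $X$ have independent restrictions to $L$. So these Lagrangians are not atomic.
\end{example}

\section{Conclusions}\label{sec:concl}

\paragraph{Vertical branes.}
Theorem \ref{thm:B} applies to every bundle which is $\hb$-hyperholomorphic for large $t$, and the resulting brane may have components which do not dominate $B$. We have proved the opposite direction only for horizontal branes. The missing step is to compare subsheaves of $\cF$ and of $\Phi\cF$ when $\cF$ has components over divisors of $B$. We have also not treated Lagrangians which lie entirely over a proper subvariety of $B$, or coisotropic branes of intermediate dimension.

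\paragraph{Morphisms.}
We used coherent $\Ext$ groups as the morphisms between $BAA$-branes. We have not identified them with Floer cohomology for $\omega_J$. Corollary \ref{cor:formal} is the coherent counterpart of the formality expected on that side; see \cite{Ml} for the conjectures.

\paragraph{Gerbes.}
Many dual fibrations are related only by a twisted Poincar\'e sheaf \cite{ADM,Bo}. Our theorems are proved for untwisted sheaves. An extension would need twisted versions of Theorem \ref{taelman} and of Proposition \ref{prop:space}.

\paragraph{Higgs bundle moduli spaces.}
For Hitchin's metric the problem remains open. Compactness enters our proofs through the Lie algebra action on cohomology and through the existence of Hermitian--Einstein metrics. On a Higgs moduli space both would have to be replaced by estimates at infinity.

\end{document}
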